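\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem*{thm}{Theorem}
\newtheorem*{cor}{Corollary}
\newtheorem*{prop}{Proposition}
\newtheorem*{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem*{defn}{Definition}
\newtheorem*{remark}{Remark}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\IZ}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\M}{\mathcal M}
\newcommand{\B}{\mathcal B}
\newcommand{\G}{\mathcal G}
\newcommand{\K}{\mathcal K}
\newcommand{\X}{\mathcal X}
\newcommand{\sfl}{\mathrm{sf}}
\newcommand{\vt}{\vartheta}
\renewcommand{\Re}{\operatorname{Re}}

\title{Stokes factors and Hitchin systems of higher rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $C$ be a compact Riemann surface and $\Sigma\to C$ a smooth, simply branched spectral curve of arbitrary degree $n$. We show that $\Sigma$ determines canonical Darboux charts on the moduli space of rank $n$ local systems, whose Stokes factors are given by a recursion with integer coefficients. These factors have the support property, grow at most exponentially, and satisfy the Kontsevich--Soibelman wall--crossing formula. Inverting the Stokes map by a sum over trees, we prove that in every rank they determine Hitchin's metric for large Higgs fields, through the integral equation conjectured by Gaiotto, Moore and Neitzke.
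\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{}
Let $C$ be a compact Riemann surface of genus at least $2$, and $\M$ the moduli space of stable Higgs bundles $p=(E,\varphi)$ of rank $n\geq2$ and degree $0$ on $C$. Solving Hitchin's equations attaches to $p$ a family of flat connections
\begin{equation}\label{eq:nabla}
\nabla_p(\zeta)=\zeta^{-1}\varphi+D+\zeta\varphi^\dagger,\qquad\zeta\in\C^*,
\end{equation}
and endows $\M$ with a hyperk\"ahler metric $g$ \cite{Hi,Si}.

Where the spectral curve $\Sigma$ is smooth there is a second, explicit hyperk\"ahler metric, the semiflat metric $g^\sf{}$. Its twistor family of symplectic forms has Darboux coordinates
\begin{equation}\label{eq:sf}
X^\sfl_\gamma(\zeta)=\chi_\gamma\exp\big(-\zeta^{-1}Z_\gamma-\zeta\overline Z_\gamma\big),\qquad\gamma\in H_1(\Sigma,\IZ).
\end{equation}
Here $Z_\gamma$ is a period of the tautological form and $\chi_\gamma$ a unitary holonomy of the spectral line bundle.

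\subsection{}
Gaiotto, Moore and Neitzke made the following conjecture \cite{GMN1,GMN2,GMN3,Ne}. A version of its first part is also due to Kontsevich and Soibelman \cite{KS2}.
\begin{itemize}
\item[(A)] The curve $\Sigma$ determines Darboux charts on the moduli space of local systems, one for each generic direction in the $\zeta$--plane. Their jumps are governed by numbers $\Omega(\gamma)$ which satisfy the support property and wall--crossing formula of \cite{KS1}.
\item[(B)] For large Higgs fields, Darboux coordinates for $g$ are obtained by solving
\end{itemize}
\begin{equation}\label{eq:GMN}
\X_\mu(\zeta)=X^\sfl_\mu(\zeta)\exp\bigg(\sum_\gamma\frac{\Omega(\gamma)\langle\mu,\gamma\rangle}{4\pi i}\int_{\R_{>0}Z_\gamma}\frac{\zeta'+\zeta}{\zeta'-\zeta}\log\big(1-\X_\gamma(\zeta')\big)\frac{d\zeta'}{\zeta'}\bigg).
\end{equation}

\subsection{}
Our interest is in the case $n\geq3$. For $n=2$, the numbers $\Omega(\gamma)$ count finite trajectories of a quadratic differential, and their wall--crossing is well understood \cite{BS,Ha,Al}. In higher rank their proposed definition uses spectral networks, whose walls create new walls when they cross and, on a compact curve, have no punctures to end on. Rigorous treatments of parts of this picture include \cite{IM,Ku,CN}, but we know of no proof of (A).

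The published results towards (B) concern the size of $g-g^\sfl$ along a ray $(E,R\varphi)$. Polynomial decay in rank two was shown in \cite{MSWW}. Exponential decay was proved on the rank two Hitchin section by Dumas--Neitzke \cite{DN}, and in all ranks by Fredrickson \cite{Fr} and Mochizuki \cite{Mo2}; see \cite{Ca} for a parabolic case. Explicit exponents are given in rank two in \cite{DN,Mo3}, and the problem of the exponent in higher rank is raised in \cite[\S1.5]{DN}.

\subsection{}
We prove (A) and (B) for all $n$, over the Zariski open set of smooth, simply branched spectral curves (Theorems \ref{th:charts}, \ref{th:factors} and \ref{th:metric}). The numbers $\Omega(\gamma)$ are computed from $\Sigma$ by a recursion on a triangulation of $C$, with no differential equation to solve. They are the only exponentially bounded numbers with the support property for which (B) holds in the form we prove. We deduce the exact exponential rate of decay of $g-g^\sfl$.

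Two further expectations of \cite{GMN3} are not established here. First, we show that $k\,\Omega(k\gamma)\in\IZ$ for primitive $\gamma$, which gives integrality of $\Omega$ only on primitive classes. Second, we bypass spectral networks rather than construct them. We do show that any formal family of local systems of the kind which a network is meant to produce coincides with our chart (Proposition \ref{pr:networks}).

\subsection{}
Our argument resembles in outline that of Bridgeland and Toledano Laredo \cite{BTL}, from whom we take the tree expansion in Lemma \ref{le:trees}. They treat a connection with a double pole, whose structure group need not be reductive, in three steps. Canonical solutions are singled out by their asymptotics on a half--plane. Decay forces the Stokes factors to lie in the weight spaces along a ray. Finally, the connection is recovered from these factors by inverting a power series as a sum over plane rooted trees.

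We take analogous steps for the monodromy of \eqref{eq:nabla}, viewed as a function of $\zeta$. The structure group becomes a group of non--linear transformations of a torus, and the weight spaces become Laurent monomials. The main new ingredient is the construction of charts on narrow sectors in Sections \ref{se:pres} and \ref{se:charts}.

We borrow several other ideas. The passage from jumps to \eqref{eq:GMN} is the argument of \cite{GMN1}, and tree expansions of its solution appear there and in \cite{FGS}. Proposition \ref{pr:factor} is a uniform variant of a factorisation theorem of \cite{KS3}. Section \ref{se:pres} combines discrete Morse theory \cite{Fo} with the Airy relation used in \cite{GMN3}. Lemma \ref{le:frames} is Levinson's classical method, and related estimates appear in \cite{KNPS,Mo1}. The one deep estimate we quote is due to Mochizuki and Szab\'o \cite{MS}.

\subsection{}
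Section \ref{se:Hitchin} recalls what we need about Hitchin systems, and Section \ref{se:results} states our results. The remaining sections prove them. Section \ref{se:trees} treats sums over trees. In Section \ref{se:pres} we show that a local system with nearly diagonal transport matrices is determined by their diagonal parts, and in Section \ref{se:charts} we apply this to \eqref{eq:nabla}. The Stokes factors are constructed in Section \ref{se:Stokes}, and the Stokes map is inverted in Section \ref{se:inversion}.

\section{Hitchin systems}\label{se:Hitchin}

Below, $c$ and $K$ denote positive constants which may change from line to line.

\subsection{The metric}\label{ss:metric}
We use the following standard facts \cite{Hi,Si}. Let $\M_B$ be the complex manifold of irreducible rank $n$ local systems on $C$, with its symplectic form $\omega(a,a')=\int_C\operatorname{tr}(a\wedge a')$. For each $\zeta$, the map $p\mapsto\nabla_p(\zeta)$ is a diffeomorphism $\M\to\M_B$, which pulls $\omega$ back to
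\[\varpi(\zeta)=\zeta^{-1}\varpi_{-1}+\varpi_0+\zeta\varpi_1.\]
Up to constant factors, the three coefficients are the holomorphic symplectic form of $\M$, the K\"ahler form of $g$, and the conjugate of the first. They determine $g$. The form $\varpi_{-1}$ is homogeneous of degree one under rescaling of $\varphi$. The harmonic metric identifies $\nabla_p(-1/\bar\zeta)$ with the conjugate dual of $\nabla_p(\zeta)$.

\subsection{Spectral curves}
Let $\B\subset\bigoplus_{k=1}^nH^0(C,K_C^k)$ be the set of $u$ such that the spectral curve $\pi:\Sigma\to C$ is smooth and exactly two sheets meet over each branch point. Write $Ru$ for the image of $u$ under $\varphi\mapsto R\varphi$.

Set $\Gamma=H_1(\Sigma,\IZ)$, with intersection form $\langle\,,\rangle$, and $H=H^1(\Sigma,\C)$, with symplectic form $\omega_0(a,a')=\int_\Sigma a\wedge a'$. Let $\lambda$ be the tautological $1$--form and $Z=[\lambda]\in H$. The differential of $Z$ identifies $T_u\B$ with $H^{1,0}$.

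Let $\T$ be the set of maps $X:\Gamma\to\C^*$ with $X_\gamma X_\mu=(-1)^{\langle\gamma,\mu\rangle}X_{\gamma+\mu}$. The space $H$ acts on $\T$ by $(Xe^a)_\gamma=X_\gamma e^{a(\gamma)}$, so $\omega_0$ is a symplectic form on $\T$.

Fix a spin structure on $C$. As in \cite[\S10]{GMN3}, it identifies $\T$ with the set of rank one local systems on the complement of the ramification divisor $\Delta\subset\Sigma$ with holonomy $-1$ around each point of $\Delta$. The number $X_\gamma$ is then the holonomy along a cycle of class $\gamma$, times a sign depending only on the cycle.

\subsection{The semiflat family}\label{th:MS}
A Higgs bundle $p$ over $u\in\B$ has the form $(\pi_*L,\pi_*\lambda)$. The flat metric of $L^2(-\Delta)$ induces a flat metric on $L$ away from $\Delta$, and hence a metric $h_\infty$ on $E$ away from the branch points. The holonomy of $L$ is a unitary point $\chi\in\T$, and we identify $p$ with the pair $(u,\chi)$.

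Using $h_\infty$ in \eqref{eq:nabla} gives a connection $\nabla^\sfl_p(\zeta)$. It is the direct image of the rank one local system \eqref{eq:sf}. The semiflat metric is defined by $\varpi^\sfl(\zeta)=X^\sfl(\zeta)^*\omega_0$.

\begin{thm}[{\cite[Thm.~1.8]{MS}}]
Let $(E,\varphi)$ range over a compact set of Higgs bundles with smooth spectral curves. Let $h_\infty s$, with $\det s=1$, be the harmonic metric of $(E,R\varphi)$. On a compact subset of $C$ which avoids all the branch points, $s-1$ is uniformly $O(e^{-cR})$ in the $C^1$--norm.
\end{thm}

\section{Statement of results}\label{se:results}

Fix $u_0\in\B$ and identify the lattices $\Gamma$ at nearby points. Choose a norm on $\Gamma\otimes\R$ and give $H$ the operator norm. Set
\[Z^0=Z(u_0),\qquad\rho_\vt=\Re(e^{-i\vt}Z^0).\]
The \emph{phase} of $\gamma$ is $\arg Z^0_\gamma$. A direction $\vt$ is \emph{admissible} if it is not the phase of any class.

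\subsection{Transformations of $\T$}\label{ss:small}
A \emph{tube} at $\vt$ is a set of the form
\[\{X\in\T:\ -\log|X|=N\rho\ \text{ with }|\rho-\rho_\vt|<r,\ N>N_0\},\]
with $r$ small. A holomorphic function on a tube is \emph{small} if it is $O(e^{-cN})$. By Cauchy's inequalities, $\sum a_\gamma X_\gamma$ is the Laurent series of a small function on some tube at $\vt$ if, and only if, $a_0=0$ and
\begin{equation}\label{eq:small}
|a_\gamma|\leq e^{K\|\gamma\|},\qquad a_\gamma=0\ \text{ unless }\ \rho_\vt(\gamma)\geq c\|\gamma\|.
\end{equation}

Let $\G_\vt$ be the set of germs of maps $A(X)=Xe^{a(X)}$, with $a$ small and $H$--valued. It is a group by Proposition \ref{pr:factor}. The \emph{support} of $A$ is $\{\gamma:a_\gamma\neq0\}$. We call $A$ \emph{integral} if $e^{a(X)(\mu)}$ has integer Laurent coefficients for every $\mu\in\Gamma$.

\subsection{Canonical charts}\label{th:charts}
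\begin{defn}
A \emph{chart} at $\vt$ is an injective holomorphic map $\Psi$ from a tube at $\vt$ to $\M_B$ with the following property. If $p$ lies over $Ru$, with $R$ large and $(u,\arg\zeta)$ close to $(u_0,\vt)$, then
\begin{equation}\label{eq:chart}
\nabla_p(\zeta)=\Psi\big(X^\sfl(p,\zeta)\,e^{y(p,\zeta)}\big),\qquad y=O(e^{-cR}),
\end{equation}
uniformly in $p$ and in $0<|\zeta|<\infty$. Germs of charts form a sheaf on the circle of directions. A chart \emph{over an arc} is a section of this sheaf.
\end{defn}

Since $\dim\T=\dim\M_B$, a chart is an open embedding. Hence $y$ is smooth in $p$ and holomorphic in $\zeta$.

\begin{thm}
For each admissible $\vt$ there is a unique chart $\Psi_\vt$ over the open arc $(\vt-\pi/2,\vt+\pi/2)$. It satisfies $\Psi_\vt^*\omega=\omega_0$.
\end{thm}

\subsection{Stokes factors}\label{th:factors}
Given classes $\sigma_\gamma\in H$ and a ray $\ell\subset\C^*$, write
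\[\sigma_\ell(X)=\sum_{Z^0_\gamma\in\ell}\sigma_\gamma X_\gamma,\qquad S_\ell(X)=Xe^{\sigma_\ell(X)}.\]
For a convex sector $V$, let $S_V$ be the composition of the $S_\ell$ with $\ell\subset V$, applied in order of increasing phase. Under \eqref{eq:support} below, each coefficient of $S_V$ involves finitely many rays.

\begin{thm}
There are classes $\sigma_\gamma$, $\gamma\neq0$, such that $\Psi_{\vt'}^{-1}\circ\Psi_\vt=S_{(\vt,\vt')}$ for all admissible $\vt<\vt'<\vt+\pi$, and the following hold.
\begin{enumerate}
\item With constants which are locally uniform in $u_0$,
\begin{equation}\label{eq:support}
|\sigma_\gamma|\leq e^{K\|\gamma\|},\qquad\sigma_\gamma=0\ \text{ unless }\ |Z^0_\gamma|\geq c\|\gamma\|.
\end{equation}
\item Each $S_\ell$ is integral and preserves $\omega_0$, and $\sigma_{-\gamma}=-\sigma_\gamma$.
\item If the boundary rays of $V$ are admissible at $u_0$, each coefficient of $S_V$ is constant as the base point varies near $u_0$.
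\end{enumerate}
\end{thm}

Part (1) contains the support property, and (3) is the wall--crossing formula. The proof computes the $\sigma_\gamma$ from $\Sigma$ alone; see Remark \ref{ss:pf factors}.

\subsection{The numbers $\Omega(\gamma)$}
Call $u_0$ \emph{generic} if $Z^0_\gamma,Z^0_\mu$ are linearly independent over $\R$ whenever $\gamma,\mu$ are. This excludes countably many proper real--analytic subsets of $\B$. Indeed, if $Z_\gamma/Z_\mu$ is real on an open set, it is constant. A real combination of $\gamma$ and $\mu$ then annihilates $H^{1,0}$, and so vanishes.

\begin{cor}
For generic $u_0$ there are unique numbers $\Omega(\gamma)=\Omega(-\gamma)$ such that
\[S_\ell(X)_\mu=X_\mu\prod_{Z^0_\gamma\in\ell}(1-X_\gamma)^{\Omega(\gamma)\langle\mu,\gamma\rangle}.\]
They satisfy the bounds \eqref{eq:support}, and $k\,\Omega(k\gamma)\in\IZ$ for primitive $\gamma$.
\end{cor}
\begin{proof}
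The function $\sigma_\ell$ is a power series in $x=X_\gamma$ for a primitive class $\gamma$. Put $b=x\,d\sigma_\ell/dx$. Since $S_\ell$ is symplectic, $a(\gamma)\,\omega_0(b,a')=a'(\gamma)\,\omega_0(b,a)$ for all $a,a'\in H$. Thus $b$ is proportional to $\langle\,\cdot\,,\gamma\rangle$, and $S_\ell(X)_\mu=X_\mu F(x)^{\langle\mu,\gamma\rangle}$ for a series $F$.

Taking $\langle\mu,\gamma\rangle=1$ shows that $F\in1+x\IZ[[x]]$. Hence $F=\prod_k(1-x^k)^{k\Omega(k\gamma)}$ with integer exponents. The bounds follow by M\"obius inversion.
\end{proof}

\subsection{Formula for the metric}\label{th:metric}
Let $\M^+$ be the set of points over $Ru$, with $u$ in a small neighbourhood of $u_0$ and $R>R_0$. For $p\in\M^+$, consider the equation
\begin{equation}\label{eq:int}
\X=X^\sfl e^{y},\qquad y(\zeta)=\frac1{4\pi i}\sum_\ell\int_\ell\frac{\zeta'+\zeta}{\zeta'-\zeta}\,\sigma_\ell\big(\X(\zeta')\big)\frac{d\zeta'}{\zeta'}.
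\end{equation}
On a ray $\ell$, $y$ means the boundary value from the clockwise side. The norm of $y$ is the supremum, over non--admissible rays, of its H\"older $C^{1/2}$--norm in the variable $\log|\zeta|$.

For generic $u_0$, this is \eqref{eq:GMN}, with the invariants and contours held at their values at $u_0$ while $p$ varies.

\begin{thm}
The following hold for large $R_0$, locally uniformly in $u_0$.
\begin{enumerate}
\item Equation \eqref{eq:int} has a unique solution of norm less than $1$. It is a convergent sum of iterated integrals indexed by plane rooted trees.
\item The limit $y_0=\lim_{\zeta\to0}y$ is real, and $\Phi(u,\chi)=(u,\chi e^{-i*y_0})$ is a diffeomorphism of $\M^+$, where $*$ is the Hodge star. Whenever $\arg\zeta$ is admissible,
\[\Phi^*\varpi(\zeta)=\X(\zeta)^*\omega_0.\]
\end{enumerate}
\end{thm}

\subsection{Decay and uniqueness}\label{co:decay}
Let $M$ be the least value of $|Z^0_\gamma|$ with $\sigma_\gamma\neq0$, or $\infty$ if there is none.

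\begin{cor}\hfill
\begin{enumerate}
\item For large $R$, the supremum of $|g-g^\sfl|_{g^\sfl}$ on the fibre over $Ru_0$ lies between $cR^{-1/2}e^{-2RM}$ and $KRe^{-2RM}$.
\item The $\sigma_\gamma$ are the only classes satisfying \eqref{eq:support} for which Theorem \ref{th:metric}(2) holds.
\end{enumerate}
\end{cor}

\section{Sums over trees}\label{se:trees}

\subsection{}\label{le:trees}
We use the following analytic form of the inversion formula of \cite[\S11]{BTL}. Let $P$ be a holomorphic map from the open unit ball of a complex Banach space to that space, with symmetric Taylor coefficients $P_k$. If $\mathsf T$ is a plane rooted tree whose root carries the subtrees $\mathsf T_1,\dots,\mathsf T_k$, $k\geq0$, set $x_{\mathsf T}=P_k(x_{\mathsf T_1},\dots,x_{\mathsf T_k})$.

\begin{lemma}
If $\sup\|P\|\leq\epsilon\leq1/100$, the equation $x=P(x)$ has exactly one solution. It equals both $\sum_{\mathsf T}x_{\mathsf T}$ and $\lim P^k(0)$, has norm at most $2\|P(0)\|$, and is holomorphic in any parameters in which $P$ is.
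\end{lemma}
\begin{proof}
Any solution has norm at most $\epsilon$. By Cauchy's inequalities, $P$ is $2\epsilon$--Lipschitz on the ball of radius $1/2$. This gives everything except the sum.

Polarisation gives $\|P_k\|\leq e^k\epsilon$, so $\|x_{\mathsf T}\|\leq e^{m-1}\epsilon^m$ if $\mathsf T$ has $m$ vertices. There are at most $4^{m-1}$ such trees, so $\sum\|x_{\mathsf T}\|<2\epsilon$. Grouping the trees by the valency of the root shows that the sum solves the equation.
\end{proof}

\subsection{}\label{pr:factor}
\begin{prop}
The set $\G_\vt$ is a group. Suppose that $A\in\G_\vt$ is supported in a subset $\mathcal C=\mathcal C'\sqcup\mathcal C''$ of $\{\gamma\neq0:\rho_\vt(\gamma)\geq c\|\gamma\|\}$, where $\mathcal C,\mathcal C',\mathcal C''$ are closed under addition. Then $A=A'\circ A''$ for unique $A',A''\in\G_\vt$ supported in $\mathcal C',\mathcal C''$.

The constants in \eqref{eq:small} for the factors and their inverses depend only on $c$ and on those for $A$. The factors and their inverses are integral if $A$ is.
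\end{prop}
\begin{proof}
For series supported in $\mathcal C$, put $\|a\|_t=\sum|a_\gamma|e^{-t\rho_\vt(\gamma)/c}$. This norm is submultiplicative. If $A=Xe^a$ and $B=Xe^b$, then $A\circ B=X\exp(b+a(Xe^b))$, and
\[a(Xe^b)=\sum a_\gamma X_\gamma e^{b(\gamma)}\]
has norm at most $\|a\|_{t-1}$ when $\|b\|_t\leq1$. This bound tends to $0$ as $t\to\infty$, at a rate depending only on the constants.

Lemma \ref{le:trees} therefore solves
\begin{equation}\label{eq:factor}
b=-\big[a(Xe^b)\big]_{\mathcal C''},
\end{equation}
where the bracket retains the terms in $\mathcal C''$. Then $B$ is supported in $\mathcal C''$ and $A\circ B$ in $\mathcal C'$.

The case $\mathcal C'=\emptyset$ produces inverses, with support in the same semigroup. In general, take $A'=A\circ B$ and $A''=B^{-1}$. They are unique because the two subgroups meet trivially.

Finally, for $\gamma\in\mathcal C''$, the vanishing of the coefficient of $X_\gamma$ in $(A\circ B)(X)_\mu/X_\mu$ determines the coefficient of $X_\gamma$ in $e^{b(\mu)}$. It is an integer polynomial in the coefficients of the series $e^{a(\mu')}$, and in coefficients of the series $e^{b(\mu')}$ with smaller $\rho_\vt$. Integrality follows by induction.
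\end{proof}

\section{Nearly diagonal local systems}\label{se:pres}

This section concerns the spectral curve at $u_0$, and makes no use of Hitchin's equations.

\subsection{Heights}\label{ss:heights}
Choose a coordinate $z$ centred at each branch point, and number the sheets there so that the first two meet. Then
\[\lambda_i=\big(c_i+O(z^{1/2})\big)dz,\qquad\lambda_1-\lambda_2=c_0z^{1/2}\big(1+O(z)\big)dz,\]
where $c_0\neq0$, $c_1=c_2$, and $c_2,\dots,c_n$ are distinct.

Put $\alpha=\Re(e^{-i\vt}\lambda)$. For $i\neq j$, we call a local primitive of $\alpha_i-\alpha_j$ the \emph{$(i,j)$--height}. It has no critical points away from the branch points. Near a branch point its leading term is the real part of a multiple of $z$ or $z^{3/2}$.

We may therefore fix a small $\eta>0$ such that, for all $\vt$, the heights are Morse functions along $|z|=\eta$ with the following properties.
\begin{itemize}
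\item[(a)] At a minimum, the height has negative derivative in $|z|$.
\item[(b)] If $c_i\neq c_j$, there is one maximum per turn, within $O(\eta^{1/2})$ of $\arg z=\vt-\arg(c_i-c_j)$.
\item[(c)] The pairs $(1,2)$ and $(2,1)$ have three maxima in all, of alternating type and about $2\pi/3$ apart. Normalised to vanish at $z=0$, the height is positive at each.
\end{itemize}
Let $C_0$ be the complement of the discs $|z|<\eta$, and $\Sigma_0=\pi^{-1}(C_0)$. Let $\kappa>0$ be any number smaller than the heights in (c) for all $\vt$, and set $\delta=\kappa/100$.

\subsection{The triangulation}\label{le:link}
Take a smooth triangulation of $C_0$ and divide each triangle into $k^2$ in the standard way. For large $k$, all angles lie in $[\beta,\pi-\beta]$ for a fixed $\beta>0$, and $|\int_e\alpha|<\delta/2$ for every $\vt$ and every edge $e$ of the lifted triangulation of $\Sigma_0$. Orient the edges, with the boundary edges running anticlockwise around the branch points.

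Given $\vt$, replace the cocycle $\alpha$ by $\alpha^0=\alpha+d\phi$, where $\phi$ is a generic and very small function on the vertices of $\Sigma_0$. Adjacent vertices then have distinct heights.

Fix a vertex $v$ and a pair $(i,j)$. The \emph{lower link} is the part of the link of $v$ spanned by the vertices lower than $v$. A boundary vertex is a \emph{peak} if both its neighbours along the boundary are lower.

\begin{lemma}
The following hold for large $k$, uniformly in $\vt$.
\begin{enumerate}
\item Exactly one peak lies next to each maximum in {\rm(b)} and {\rm(c)}, and there are no others.
\item Every lower link is non--empty.
\item The lower link of $v$ is connected unless $v$ is a peak. In that case each component contains a neighbour of $v$ along the boundary.
\end{enumerate}
\end{lemma}
\begin{proof}
Part (1) holds because the heights are Morse on the boundary.

On the star of $v$, the height is linear up to $O(k^{-2})$, with gradient bounded below. The linear part thus decides which neighbours are lower, except for those within an angle $\beta/3$ of the level line. There is at most one such neighbour at each end of that line. The lower neighbours are therefore those in an arc of directions of length at least $\pi-2\beta/3$. This proves (2) and (3) at interior vertices.

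At a boundary vertex the neighbours form a fan. An arc can meet the fan in two components only if each contains an end of the fan, which gives (3). If neither boundary neighbour is lower, then $v$ lies next to a minimum. Its remaining neighbours are then lower by (a), which gives (2).
\end{proof}

For each $(v,i,j)$, select an edge joining $v$ to a lower vertex, taking a boundary edge whenever possible. We call it \emph{chosen} for $(i,j)$. At a peak, the other boundary edge is called \emph{critical} for $(i,j)$. Thus, for each pair, every boundary edge is either chosen or critical.

\subsection{Presentations}\label{le:normalise}
A \emph{presentation} of a local system on $C$ consists of a basis, indexed by the sheets, at each vertex of $C_0$. We require each transport matrix $T(e)$ to have invertible diagonal part $\Lambda(e)$, and write
\[T(e)=\Lambda(e)\big(1+w(e)\big),\]
with $w(e)$ off--diagonal. We regard $\Lambda$ as a $\C^*$--valued $1$--cochain on $\Sigma_0$. Rescaling the basis vectors changes it by a coboundary. The presentation is \emph{normalised} if $w_{ij}(e)=0$ whenever $e$ is chosen for $(i,j)$.

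We say that $\Lambda$ has \emph{scale} $N$ if $-N^{-1}\log|\Lambda|$ lies in a sufficiently small, fixed neighbourhood of $\alpha^0$. Then $|\Lambda(e)^{\pm1}|\leq e^{\delta N}$, and $|\Lambda_i/\Lambda_j|\leq e^{-cN}$ along any edge traversed in the direction of increasing $(i,j)$--height. We always take $N$ large. All estimates remain valid on a slightly larger neighbourhood.

\begin{lemma}
A presentation of scale $N$ with $|w|\leq e^{-\kappa N/2}$ is normalised by a unique change of bases $1+\xi_v$ with $\xi_v$ off--diagonal and $|\xi_v|<e^{-\kappa N/4}$. The new matrices are $\Lambda(e)\big(1+O(e^{2\delta N}\max|w|)\big)$.
\end{lemma}
\begin{proof}
For $e:v_0\to v_1$, the new matrix is
\[\Lambda\,(1+\Lambda^{-1}\xi_{v_1}\Lambda)^{-1}(1+w)(1+\xi_{v_0}).\]
Its $(i,j)$--entry vanishes when
\begin{equation}\label{eq:gauge}
(\xi_{v_0})_{ij}-\frac{\Lambda_j}{\Lambda_i}(\xi_{v_1})_{ij}+w_{ij}+Q=0,
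\end{equation}
where $Q$ collects the terms of degree at least two in $\xi_{v_0}$, $\Lambda^{-1}\xi_{v_1}\Lambda$ and $w$.

For each $(v,i,j)$, solve this equation on the chosen edge for the linear term $(\xi_v)_{ij}$. As $v$ is the higher end, the other linear term in $\xi$ has a coefficient of modulus at most $e^{-cN}$, and $w_{ij}+Q$ has one of modulus at most $1$. On the stated ball, $Q=O(e^{(4\delta-\kappa/2)N})$. Lemma \ref{le:trees} applies after rescaling the ball, and gives $\xi=O(\max|w|)$.
\end{proof}

\subsection{Branch points}\label{le:Airy}
\begin{lemma}
The following hold in a normalised presentation.
\begin{enumerate}
\item The product of $\Lambda$ along a boundary circle of $\Sigma_0$ is $-1$ if the circle surrounds a point of $\Delta$, and $1$ otherwise.
\item If $e$ is critical for $(i,j)$, then $w_{ij}(e)=0$ unless $\{i,j\}=\{1,2\}$. In that case it is, up to a fixed sign, the product of $\Lambda$ along the boundary from sheet $j$ to sheet $i$ over the source of $e$.
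\end{enumerate}
\end{lemma}
\begin{proof}
Cut the boundary circle of $C_0$ at a vertex which, like its antipode, is far from the maxima. Let $e_1,\dots,e_r$ be its edges and $\tau$ the matrix of the transposition $(12)$. The local system extends over the disc, so
\[\tau\,T(e_r)\cdots T(e_1)=1.\]
An off--diagonal entry of $T(e)$ vanishes unless $e$ is critical for it.

Decompose matrices into blocks according to the partition $\{1,2\},\{3\},\dots,\{n\}$, and let $D(e)$ be the block diagonal part of $T(e)$. It is diagonal except on three edges, where it is triangular. Moving these factors to the left gives
\[\tau\,D(e_r)\cdots D(e_1)\cdot U_r\cdots U_1=1,\]
where $U_l$ is $D(e_l)^{-1}T(e_l)$ conjugated by $D(e_{l-1})\cdots D(e_1)$.

By (b), there is a real linear function $f$ on $\C$ such that the blocks $(a,b)$ occurring in $U_l-1$ have $f(c_a-c_b)>0$ on the first half of the circle, and $f(c_a-c_b)<0$ on the second. The two half--products thus lie in opposite block unipotent groups. By uniqueness of the Gauss decomposition, each equals $1$, and
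\begin{equation}\label{eq:blocks}
\tau\,D(e_r)\cdots D(e_1)=1.
\end{equation}

Suppose that some $U_l\neq1$ in the first half. Among the non--zero off--diagonal blocks occurring there, take $(a,b)$ with $f(c_a-c_b)$ least. No product of two or more blocks contributes to this block of the half--product, so $\sum_l(U_l)_{ab}=0$.

If $a$ and $b$ are singletons, this sum has a single term, a contradiction. Otherwise it has two contributions, one from each of the sheets $1$ and $2$, located on nearby edges. At most one non--diagonal $D(e)$ lies between these edges. Up to a common invertible factor, the contributions are therefore multiples of one coordinate vector and of the image of the other under an invertible triangular matrix. These vectors are independent, again a contradiction. The second half is treated likewise, so $T(e)=D(e)$ for all $e$.

For singletons, \eqref{eq:blocks} gives (1). On the block $\{1,2\}$, rescale the bases so that $\Lambda=1$ except on one lift of $e_r$, where it equals $q$. After exchanging the labels $1,2$ if necessary, \eqref{eq:blocks} reads
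\[\begin{pmatrix}0&1\\q&0\end{pmatrix}
\begin{pmatrix}1&s_3\\0&1\end{pmatrix}
\begin{pmatrix}1&0\\s_2&1\end{pmatrix}
\begin{pmatrix}1&s_1\\0&1\end{pmatrix}=1.\]
Its only solution is $s_2=1$, $s_1=s_3=q=-1$. Undoing the rescaling completes the proof.
\end{proof}

\subsection{The recursion}\label{pr:recursion}
Write $\Lambda^X$ for a $\C^*$--valued cocycle on $\Sigma_0$ with holonomy $X\in\T$. If it is taken equal to $1$ on a spanning tree, its values are signed monomials in $X$. If $X$ lies in a small tube at $\vt$, it can instead be rescaled to have large scale.

\begin{prop}
To each $\Lambda^X$ of scale $N$ one can attach matrices $T^X(e)$, holomorphically and compatibly with rescaling, with the following properties.
\begin{enumerate}
\item $T^X(e)=\Lambda^X(e)\big(1+O(e^{-9\kappa N/10})\big)$.
\item When $\Lambda^X$ is rescaled to be $1$ on a spanning tree, the entries of $T^X$ have integer Laurent coefficients.
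\item Every normalised presentation of scale $N$ with $|w|\leq e^{-3\kappa N/4}$ equals $T^X$ for a cocycle $\Lambda^X=\Lambda\,(1+O(e^{-\kappa N}))$.
\end{enumerate}
\end{prop}
\begin{proof}
We derive a system of equations satisfied by any presentation as in (3), and define $T^X$ as its solution.

Around a triangle $t$, the product of the matrices $T(e)^{\pm1}$ is $1$. Moving the diagonal factors to the left gives
\begin{equation}\label{eq:triangle}
\Lambda(\partial t)^{-1}=\prod_{e\subset\partial t}\big(1+w'(e)\big)^{\pm1},
\end{equation}
where $w'(e)$ is $w(e)$ conjugated by at most three of the matrices $\Lambda^{\pm1}$.

\emph{Diagonal entries.} Choose a spanning tree of the dual graph of the connected surface $\Sigma_0$, and let $Y$ be the union of the edges it does not cross. The complement of $Y$ is a disc, whose boundary is homologous in $Y$ to $\partial\Sigma_0$. Since $\Delta$ has even degree, Lemma \ref{le:Airy}(1) shows that $\Lambda|_Y$ extends uniquely to a cocycle $\Lambda^X$, with $X\in\T$.

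Write $\Lambda=\Lambda^X(1+m)$, so that $m=0$ on $Y$. Any other edge $e$ cuts the dual tree in two, and
\begin{equation}\label{eq:m}
1+m(e)=\prod_t\Lambda(\partial t)^{\pm1},
\end{equation}
the product being over the triangles of $\Sigma_0$ on one side. By the diagonal part of \eqref{eq:triangle}, the right--hand side is $1$ plus terms of degree at least two in $w$. In particular $m=O(e^{-\kappa N})$.

\emph{Off--diagonal entries.} Let $\widehat w_{ij}(e)$ be $w_{ij}(e)$ transported by $\Lambda^X_i/\Lambda^X_j$ from the source of $e$ to its higher end $v$. If $e$ is chosen or critical for $(i,j)$, this number is known. By Lemma \ref{le:Airy}(2) and \ref{ss:heights}(c), it is zero or a signed monomial in $\Lambda^X$ of modulus at most $e^{-(\kappa-2\delta)N}$.

Otherwise, Lemma \ref{le:link} provides a path $e'_1,\dots,e'_r$ in the lower link of $v$, from the lower end of $e$ to the lower end of a chosen or critical edge $e_*$ at $v$. Base the relation \eqref{eq:triangle} at $v$ for each of the triangles spanned by $v$ and $e'_l$, and add the $(i,j)$--entries with suitable signs. The intermediate edges at $v$ cancel, leaving
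\begin{equation}\label{eq:w}
\widehat w_{ij}(e)=\pm\widehat w_{ij}(e_*)+\sum_{l=1}^r\pm\mu_l\,\widehat w_{ij}(e'_l)+Q.
\end{equation}
Here $Q$ has degree at least two in $x=(m,\widehat w)$. The factor $\mu_l$ is the value of $\Lambda^X_i/\Lambda^X_j$ on the edge going up to $v$ from the higher end of $e'_l$, so $|\mu_l|\leq e^{-cN}$.

\emph{Solution.} Insert the known values into \eqref{eq:m} and \eqref{eq:w}. This gives an equation $x=P(x)$, where $P$ is a power series whose coefficients are integer Laurent polynomials in $\Lambda^X$. On the ball $|x|<e^{-2\kappa N/3}$, the constant term of $P$ is $O(e^{-(\kappa-2\delta)N})$, the linear term is $O(e^{-cN}|x|)$, and the rest is $O(e^{20\delta N}|x|^2)$.

Lemma \ref{le:trees} gives a unique solution, of size $O(e^{-(\kappa-2\delta)N})$. This defines $T^X$ and proves (1) and (3).

Holomorphic functions on a tube with integer Laurent coefficients are closed under products and locally uniform limits. Applying this to the iterates $P^k(0)$ proves (2).
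\end{proof}

\section{Construction of charts}\label{se:charts}

\subsection{}\label{le:frames}
Let $p$ lie over $Ru$, with $u$ near $u_0$. Over a neighbourhood of $C_0$, identify the spectral curves of $u$ and $u_0$. The harmonic metric is $h_\infty s$, so its Chern connection and adjoint Higgs field are $\bar\partial+s^{-1}\partial_\infty s$ and $s^{-1}\varphi^\dagger_\infty s$, where $\partial_\infty$ and $\varphi^\dagger_\infty$ are the operators attached to $h_\infty$.

By Theorem \ref{th:MS}, on this neighbourhood,
\[\nabla_p(\zeta)=\nabla^\sfl_p(\zeta)+b,\qquad|b|\leq\epsilon=Ke^{-cR},\]
for $|\zeta|\leq1$. For $|\zeta|\geq1$ the same holds for $s\nabla_p(\zeta)s^{-1}$, which we use instead.

In a local parallel unitary eigenframe, $\nabla^\sfl=d+\operatorname{diag}(a_i)$, where
\[\Re a_i=N\Re(e^{-i\arg\zeta}\lambda_{u,i}),\qquad N=R(|\zeta|+|\zeta|^{-1}).\]

\begin{lemma}
There is $r>0$, independent of $p$ and $\zeta$, such that on each ball of radius $r$ centred in $C_0$ there is an isomorphism $G=1+O(\epsilon)$ from $\nabla^\sfl$ to $\nabla^\sfl+b$.
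\end{lemma}
\begin{proof}
By compactness we may work near a fixed point $v$ and a fixed value of $\arg\zeta$. Choose a tangent vector at $v$ on which the forms $\Re a_i$ take distinct values, and number the sheets so that these values decrease. Take points $v_\mp$ slightly before and after $v$ in this direction. For $q$ near $v$, the same ordering holds along the broken line $v_-qv_+$.

Let $A_i$ be a primitive of $a_i$. Fix $j$, and consider on this line the equations
\[f_i(t)=\delta_{ij}-\int^te^{(A_i-A_j)(t')-(A_i-A_j)(t)}\,(bf)_i(t'),\]
where the integral starts at $v_-$ if $i\leq j$, and at $v_+$ if $i>j$. The exponential has modulus at most $1$. The series of iterated integrals obtained by Picard iteration therefore converges to a unique solution, with $f_i=\delta_{ij}+O(\epsilon)$.

The equations say that $e^{-A_j}f$ is a flat section satisfying conditions at $v_\pm$ which do not involve $q$. Since the connection is flat, uniqueness shows that this section is independent of $q$. Take $f$ as the $j$th column of $G$.
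\end{proof}

\subsection{}\label{pr:exist}
Decrease $\kappa$ so that, for all $\vt$, every height drops by at least $2\kappa$ between the centre of any ball of radius $r/2$ centred in $C_0$ and some other point of that ball. Then fix one triangulation as in \ref{le:link}, with edges shorter than $r/2$.

\begin{prop}
For every $\vt$, the matrices $T^X$ define a chart $\Psi$ at $\vt$.
\end{prop}
\begin{proof}
Let $(u,\arg\zeta)$ be close to $(u_0,\vt)$. At each vertex $v$, choose $G_v$ as in Lemma \ref{le:frames}, and take as basis the image of a unitary eigenframe. The transport along $e:v\to v'$ is
\[\Lambda^\sfl(e)\cdot(G_{v'}^{-1}G_v)(v),\]
where $\Lambda^\sfl$ is the transport of $\nabla^\sfl$.

Now $G_{v'}^{-1}G_v$ is a flat automorphism of $\nabla^\sfl$, equal to $1+O(\epsilon)$ on the ball of radius $r/2$ about $v$. The modulus of its $(i,j)$--entry is proportional to $\exp(-\int\Re(a_i-a_j))$. Comparing $v$ with a lower point of the ball shows that, for $i\neq j$, this entry is $O(\epsilon e^{-\kappa N})$ at $v$.

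Rescale the bases by $e^{N\phi}$. We obtain a presentation of scale $N$ with $|w|\leq e^{-9\kappa N/10}$. By Lemma \ref{le:normalise} and Proposition \ref{pr:recursion}(3), $\nabla_p(\zeta)$ is presented by $T^{X(p,\zeta)}$, where
\[X(p,\zeta)=X^\sfl(p,\zeta)\,e^{y},\qquad y=O(e^{-cR}).\]

Now fix $\zeta=e^{i\vt}$. The construction is continuous in $p$. Since $dZ$ has image $H^{1,0}$, the map $u\mapsto\Re(e^{-i\vt}Z)$ is a local diffeomorphism, and it commutes with rescaling. We may therefore regard $y$ as a continuous function of $X^\sfl$ on a tube.

For $X$ in a smaller tube, Brouwer's theorem solves $a=-y(Xe^a)$ in the unit ball of $H$. Thus every such $X$ equals $X(p,e^{i\vt})$ for some $p$. It follows that $T^X$ is flat and defines an irreducible local system $\Psi(X)$. Moreover $\Psi(X)$ determines $p$, and hence $X$, so $\Psi$ is injective.

Finally, $X(p,\zeta)$ lies in this smaller tube whenever $R$ is large and $(u,\arg\zeta)$ is close enough to $(u_0,\vt)$.
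\end{proof}

We call these charts \emph{elementary}. Each is also a chart at all nearby directions and base points.

\subsection{}\label{le:compare}
\begin{lemma}
The germs of charts at $\vt$ form a torsor under $\G_\vt$. Two elementary charts on our triangulation which are both defined at $\vt$ differ by an integral element.
\end{lemma}
\begin{proof}
The group $\G_\vt$ acts freely on charts by composition. Given two charts, take $\zeta=e^{i\vt}$ in \eqref{eq:chart}. The Brouwer argument above shows that $\Psi'^{-1}\circ\Psi$ is defined on a tube. It has the form $Xe^{O(e^{-cR})}$ there, with $R$ comparable to $N$, so it lies in $\G_\vt$.

For elementary charts, apply Lemma \ref{le:normalise} to the matrices $T^X$ of the first, using the chosen edges of the second. By Proposition \ref{pr:recursion}(1), the result satisfies the hypothesis of \ref{pr:recursion}(3). Hence $\Psi'^{-1}\Psi(X)$ is given by products of the new diagonal entries along cycles in $Y$. These have integer Laurent coefficients, because $T^X$ does and \eqref{eq:gauge} has integer coefficients.
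\end{proof}

We call a chart \emph{integral} if it differs locally from the elementary ones by integral elements.

\subsection{}\label{le:omega}
\begin{lemma}
For any chart $\Psi$ at $\vt$, the coefficients of $\Psi^*\omega-\omega_0$ in a basis of translation--invariant forms are small.
\end{lemma}
\begin{proof}
This property is preserved by $\G_\vt$, so we may assume that $\Psi$ is elementary. Take $\Lambda^X=1$ on a spanning tree containing all edges but one of each boundary circle of $\Sigma_0$. By Lemma \ref{le:Airy}, the boundary matrices of $T^X$ are constant. We can thus cone off the discs, with constant matrices on the new edges.

A tangent vector $a\in H$ is sent to the class of the cocycle $-T^X(e)^{-1}\partial_aT^X(e)$, which vanishes on the discs. Rescale the bases by constants so that $\Lambda^X$ has scale $N$ at the point considered. By Proposition \ref{pr:recursion}(1) and Cauchy's inequalities, the cocycle is
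\[-\partial_a\log\Lambda^X(e)+O(|a|e^{-9\kappa N/10}).\]

The form $\omega$ is computed by the simplicial cup product. This is a signed sum, over the triangles, of traces of products of two such matrices, one of them conjugated by some $T^X(e)$. Up to $O(e^{-\kappa N/2})$, only the diagonal terms remain. Their sum is the cup product on $\Sigma$ of cocycles representing $-a$ and $-a'$, which is $\omega_0(a,a')$.
\end{proof}

\section{Computation of the Stokes factors}\label{se:Stokes}

\subsection{}\label{le:glue}
\begin{lemma}
There is an integral chart over every closed arc of length less than $\pi$.
\end{lemma}
\begin{proof}
Elementary charts cover the circle. It therefore suffices to merge integral charts $\Psi_1$ over $[\vt_1,\vt_2]$ and $\Psi_2$ over $[\vt_2,\vt_3]$, where $\vt_3-\vt_1<\pi$.

Write $\Psi_1=\Psi_2\circ A$ with $A\in\G_{\vt_2}$. By Proposition \ref{pr:factor}, $A=A'\circ A''$, where $A'$ is supported on phases greater than $(\vt_1+\vt_3)/2$ and $A''$ on the remaining ones. By \eqref{eq:small}, $A''\in\G_\vt$ for all $\vt\in[\vt_1,\vt_2]$, and $A'\in\G_\vt$ for all $\vt\in[\vt_2,\vt_3]$. The charts $\Psi_1\circ A''^{-1}$ and $\Psi_2\circ A'$ agree at $\vt_2$, and so glue.
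\end{proof}

\subsection{Proof of Theorem \ref{th:charts}}\label{ss:pf charts}
Given $\vt_0$, choose integral charts
\[\Psi_1\text{ over }[\vt_0-\tfrac{2\pi}3,\vt_0+\tfrac\pi6],\qquad\Psi_2\text{ over }[\vt_0-\tfrac\pi6,\vt_0+\tfrac{2\pi}3].\]
On the overlap, $\Psi_1=\Psi_2\circ S$. The transformation $S$ plays the role of a Stokes multiplier. It is supported on phases within $\pi/3$ of $\vt_0$.

For admissible $\vt$ with $|\vt-\vt_0|<\pi/6$, factor $S=S_{>\vt}\circ S_{<\vt}$ according to phase, and set
\begin{equation}\label{eq:canonical}
\Psi_\vt=\Psi_1\circ S_{<\vt}^{-1}=\Psi_2\circ S_{>\vt}.
\end{equation}
The first expression is a chart over $(\vt-\pi/2,\vt_0+\pi/6]$, and the second over $[\vt_0-\pi/6,\vt+\pi/2)$. This proves existence.

Suppose that a function is small at every $\vt'$ with $|\vt'-\vt|<\pi/2$. Its Laurent series is independent of $\vt'$, so each $\gamma$ in its support has $\rho_{\vt'}(\gamma)>0$ for all such $\vt'$. This forces $\gamma$ to have phase $\vt$. As $\vt$ is admissible, the function vanishes. Together with Lemma \ref{le:compare}, this proves uniqueness. Together with Lemma \ref{le:omega}, it proves that $\Psi_\vt^*\omega=\omega_0$.\qed

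\subsection{Proof of Theorem \ref{th:factors}}\label{ss:pf factors}
For a ray $\ell$ within $\pi/6$ of $\vt_0$, factor
\[S=S_{>\ell}\circ S_\ell\circ S_{<\ell}.\]
By \eqref{eq:canonical} and uniqueness of factorisation, $\Psi_{\vt'}^{-1}\circ\Psi_\vt=S_{<\vt'}\circ S_{<\vt}^{-1}$ is the ordered composition of the $S_\ell$ between $\vt$ and $\vt'$. Wider sectors are treated by subdividing them.

In particular, $S_\ell$ is the coefficientwise limit of $\Psi_{\vt'}^{-1}\circ\Psi_\vt$ as the sector shrinks to $\ell$. It is therefore independent of all choices and preserves $\omega_0$. Finitely many $\vt_0$ suffice to cover the circle, so Proposition \ref{pr:factor} gives integrality and \eqref{eq:support}.

The charts $\Psi_1,\Psi_2$, and hence $S$, also serve for base points near $u_0$. Only the partition by phase changes. The bounds of Proposition \ref{pr:factor} do not depend on the partition, which gives local uniformity. A given coefficient of a factor depends on the partition of only finitely many classes. This partition is locally constant when the dividing rays are admissible, which proves (3).

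Finally, let $\iota(X)=\overline X^{\,-1}$. Then $\iota X^\sfl(-1/\bar\zeta)=X^\sfl(\zeta)$. By \ref{ss:metric}, the conjugate dual of $\Psi_\vt\circ\iota$ is a chart over the opposite half--circle, and so equals $\Psi_{\vt+\pi}$. Hence $S_{-\ell}=\iota\circ S_\ell\circ\iota$, that is, $\sigma_{-\gamma}=-\overline{\sigma_\gamma}$. The classes $\sigma_\gamma$ are rational by integrality.\qed

\begin{remark}
The $\sigma_\gamma$ are obtained by solving \eqref{eq:m}--\eqref{eq:w}, then \eqref{eq:gauge}, and then \eqref{eq:factor} finitely many times. Each step is a sum over trees which depends only on the triangulated spectral curve and its tautological form.
\end{remark}

\subsection{Comparison with spectral networks}\label{pr:networks}
By a \emph{monomial} we now mean the transport of $\Lambda^X$ along a path in $\Sigma_0$.

\begin{prop}
Let $\vt$ be admissible, and let $\mathcal V$ be a local system on $C$ whose transport matrices are formal sums of monomials. Assume that for each $\vt'$ with $|\vt'-\vt|<\pi/2$ there is $\kappa>0$ with the following property. On arbitrarily fine triangulations as in \ref{le:link},
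\[T(e)=\Lambda^X(e)(1+t(e)),\]
where each monomial of $t(e)$ has modulus at most $e^{-\kappa N}$ whenever $\Lambda^X$ has scale $N$ in the direction $\vt'$. Then the traces of the holonomies of $\mathcal V$ are the Laurent series of those of $\Psi_\vt$.
\end{prop}
\begin{proof}
Fix $\vt'$. The series concerned are supported in translates of a closed cone on which $\rho_{\vt'}$ is positive, and such series form an integral domain. Measure a series by the largest modulus of its monomials.

The equations of \ref{le:normalise} and \ref{pr:recursion} are contractions for these non--archimedean norms, by the same estimates. Lemma \ref{le:Airy} is purely algebraic. Hence $\mathcal V\cong\Psi_\vt\circ B$, where $B$ is a formal transformation satisfying the support condition in \eqref{eq:small} at $\vt'$.

Such a $B$ is unique. Indeed, if a formal transformation fixes all traces of $\Psi_\vt$, its logarithm is a vector field annihilating them. Some set of traces has non--zero Jacobian, so this vector field is zero.

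Thus $B$ is locally constant in $\vt'$, and the argument of \ref{ss:pf charts} shows that $B=1$.
\end{proof}

\begin{remark}
The hypothesis describes the intended output of the non--abelianisation of \cite{GMN3}. There, each monomial of $t(e)$ contains a detour to the branch points along trajectories of phase $\vt$. Such a detour is exponentially small in every direction within $\pi/2$ of $\vt$.
\end{remark}

\section{Inversion of the Stokes map}\label{se:inversion}

\subsection{Proof of Theorem \ref{th:metric}(1)}\label{ss:K}
Write \eqref{eq:int} as $y=\K(y)$, on the Banach space of bounded families of $C^{1/2}$ functions indexed by the non--admissible rays. In the variable $\tau=\log\zeta$, rotated so that $\ell$ is the real line, the kernel is $\coth((\tau'-\tau)/2)$.

By the Plemelj--Privalov theorem \cite{Mu}, the transform of a function $f$ is bounded in $C^{1/2}$ on the closed strip $0\leq\operatorname{Im}\tau\leq2\pi$ by a constant times $\|f\cosh\tau\|_{C^{1/2}}$. This bound does not depend on the angle between the two rays.

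For $p$ over $Ru$, we have $|X^\sfl_\gamma|=\exp(-2Rm_\gamma\cosh\tau)$ on the ray of $\gamma$, where
\[m_\gamma=\Re\big(e^{-i\arg Z^0_\gamma}Z_\gamma(u)\big).\]
By \eqref{eq:support}, $m_\gamma\geq c\|\gamma\|$ if $\sigma_\gamma\neq0$ and $u$ is near $u_0$. Since $C^{1/2}$ is a Banach algebra, $\K$ is holomorphic on the unit ball, and
\begin{equation}\label{eq:K}
\sup\|\K\|\leq KR\sum_{\sigma_\gamma\neq0}e^{K\|\gamma\|-2Rm_\gamma}=O(e^{-cR}).
\end{equation}
Lemma \ref{le:trees} now proves (1).\qed

The estimate \eqref{eq:K} persists when $Z$, $\overline Z$ and $\log\chi$ vary independently in complex balls of radius one. It therefore also bounds the derivatives of $y$ in these variables. As $\zeta\to0$ or $\infty$, the kernel tends to $1$ or $-1$, so $y$ tends to $y_0$ or $-y_0$. By Vitali's theorem, the derivatives converge too.

\subsection{}\label{ss:Liouville}
We next show that the monodromy of \eqref{eq:nabla} solves \eqref{eq:int}. Fix $p=(u,\chi)\in\M^+$ and write
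\[X^\vt(\zeta)=\Psi_\vt^{-1}(\nabla_p(\zeta))=X^\sfl(\zeta)\,e^{y^\vt(\zeta)}.\]
Use \eqref{eq:canonical}, with $\vt_0$ the multiple of $\pi/12$ nearest to $\vt$. Then $X^\vt$ is obtained from one of finitely many charts by the uniformly bounded transformation $S_{<\vt}$. Hence $\M^+$ can be chosen independently of $\vt$, and $y^\vt$ is holomorphic and uniformly $O(e^{-cR})$ for $|\arg\zeta-\vt|\leq\pi/8$.

The same holds for the one--sided limits $X^{\ell}$ defined by $S_{<\ell}$. Put $f_\ell=\sigma_\ell(X^\ell)$. Within $\pi/8$ of $\ell$,
\[|f_\ell(\zeta)|\leq\sum_{Z^0_\gamma\in\ell}e^{-cR\|\gamma\|(|\zeta|+|\zeta|^{-1})}.\]
For nearby admissible $\vt<\vt'$, Theorem \ref{th:factors} gives
\begin{equation}\label{eq:jump}
y^{\vt'}-y^\vt=\sum_{\vt<\arg\ell<\vt'}f_\ell.
\end{equation}
Indeed, this holds coefficientwise as an identity of Laurent series in the chart $\Psi_1$, and both sides converge absolutely.

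Let $z^\vt$ be the sum of integrals in \eqref{eq:int} with densities $f_\ell$, each term being continued analytically from the ray of phase $\vt$ to the sector $|\arg\zeta-\vt|<\pi/24$. Rotate the contours within $\pi/12$ of $\vt$ away from it by $\pi/12$. This shows that $z^\vt$ is holomorphic and $O(e^{-cR})$.

By the residue theorem, the $z^\vt$ also satisfy \eqref{eq:jump}. The functions $y^\vt-z^\vt$ therefore glue to a bounded holomorphic function on $\C^*$, which is a constant $\psi(p)=O(e^{-cR})$.

Let $\pm y_0$ be the limits of $z^\vt$ at $0$ and $\infty$. By \ref{ss:pf factors},
\[y^{\vt+\pi}(-1/\bar\zeta)=-\overline{y^\vt(\zeta)}.\]
Letting $\zeta\to0$ gives $\psi-y_0=-\overline{\psi+y_0}$. Thus $\psi$ is imaginary and $y_0$ is real.

Set $\Theta(p)=(u,\chi e^\psi)$. Then $z$ solves \eqref{eq:int} at the point $\Theta(p)$, and its norm is $O(e^{-cR})$ by Cauchy's inequalities. By uniqueness,
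\begin{equation}\label{eq:same}
X^\vt(p,\zeta)=\X(\Theta(p),\zeta),\qquad\arg\zeta=\vt.
\end{equation}

\subsection{Proof of Theorem \ref{th:metric}(2)}\label{ss:Phi}
Take $|\zeta|=1$. The map $X^\vt(\,\cdot\,,\zeta)$ is a local diffeomorphism. So is $\X(\,\cdot\,,\zeta)$, being $C^1$--close to $X^\sfl$. Since $\Theta$ is continuous, \eqref{eq:same} shows that it is a local diffeomorphism. It preserves each torus fibre and is homotopic to the identity there, so it is a diffeomorphism. Theorem \ref{th:charts} now gives
\[\varpi(\zeta)=\Theta^*\X(\zeta)^*\omega_0.\]

It remains to show that $\Theta^{-1}=\Phi$. Equivalently, we must show that
\[\nu=y_0+\psi=\lim_{\zeta\to0}y^\vt\]
lies in $H^{1,0}$. Consider the $1$--form $\theta=\omega_0(dZ,\nu)$ on $\M^+$. As $\zeta\to0$,
\[d\log X^\vt=-\zeta^{-1}dZ+d\log\chi+d\nu+o(1).\]
Since $H^{1,0}$ is isotropic, the limit of $\zeta\varpi(\zeta)$ gives $\varpi_{-1}-\varpi^\sfl_{-1}=d\theta$.

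The left--hand side is homogeneous of degree one under the rescaling maps $p\mapsto Rp$. The pull--backs of $\theta$ under these maps tend to zero locally uniformly. Passing to the limit in the sense of distributions gives $d\theta=0$. As $\theta$ has type $(1,0)$, it is holomorphic.

Multiplying $\varphi$ by $e^{it}$ has the same effect on $\nabla_p$ and on $X^\sfl$ as multiplying $\zeta$ by $e^{-it}$. Hence $\nu$ is unchanged for small real $t$, and $\theta$ has weight one. Being holomorphic, $\theta$ is then homogeneous of degree one under real rescaling as well. It decays, so it vanishes. Since $H^{1,0}$ is Lagrangian, $\nu\in H^{1,0}$.

All the constants used are locally uniform in $u_0$ by \ref{ss:pf factors}.\qed

\subsection{Proof of Corollary \ref{co:decay}}
Over $Ru_0$, the sum in \eqref{eq:K} gives the bound $O(Re^{-2RM})$. This bounds $y$, $\Phi-\mathrm{id}$ and their first derivatives. In the variables $Z,\overline Z,\log\chi$, the form $\varpi^\sfl(\zeta)$ is constant and $g^\sfl$ is comparable to the Euclidean metric. Applying Theorem \ref{th:metric} at three values of $\zeta$ proves the upper bound in (1).

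Next restrict $\varpi(\zeta)$ to the fibre over $Ru_0$ and let $\zeta\to0$. On tangent vectors $a,a'\in iH^1(\Sigma,\R)$, the limit is
\[\omega_0(a+\partial_a\nu,\;a'+\partial_{a'}\nu).\]
The quadratic term vanishes since $\nu\in H^{1,0}$. If $\nu=\sum\nu_\gamma\chi_\gamma$, the Fourier coefficient of this form at $\gamma\neq0$ is
\begin{equation}\label{eq:Fourier}
a'(\gamma)\,\omega_0(a,\nu_\gamma)-a(\gamma)\,\omega_0(a',\nu_\gamma).
\end{equation}
It vanishes only if $\nu_\gamma$ is a complex multiple of the real class dual to $\gamma$, and hence only if $\nu_\gamma=0$. The metric therefore determines the non--constant Fourier coefficients of $y_0=\Re\nu$.

Let $\sigma'_\gamma$ be a different family satisfying \eqref{eq:support}, and $M'$ the least $|Z^0_\gamma|$ with $\sigma_\gamma\neq\sigma'_\gamma$. By \eqref{eq:K}, $\K-\K'=O(Re^{-2RM'})$, while $\K$ and $\K'$ are $O(e^{-cR})$. Hence
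\[y-y'=(\K-\K')(0)+O(e^{-(2M'+c)R}).\]
Letting $\zeta\to0$, and writing $K_0$ for the modified Bessel function,
\begin{equation}\label{eq:Bessel}
y_0-y'_0=\frac{K_0(2RM')}{2\pi i}\sum_{|Z^0_\gamma|=M'}(\sigma_\gamma-\sigma'_\gamma)\chi_\gamma+O(e^{-(2M'+c)R}).
\end{equation}
Composing the two functions with $\Phi^{-1}$ and $\Phi'^{-1}$ affects only the error term. Indeed, these maps differ from each other by $O(Re^{-2RM'})$ and from the identity by $O(e^{-cR})$, and $dy_0,dy'_0$ are $O(e^{-cR})$.

Since $K_0(x)\sim(\pi/2x)^{1/2}e^{-x}$, the two families give different metrics for large $R$. This proves (2). Taking $\sigma'=0$ in \eqref{eq:Bessel} and using \eqref{eq:Fourier} proves the lower bound in (1).\qed

\end{document}
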